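\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\Z}{\mathbb Z}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\gb}{\beta}
\newcommand{\gs}{\sigma}
\newcommand{\gL}{\Lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\lra}{\leftrightarrow}
\newcommand{\Ef}[1]{\bbE^{\rm f}_{#1}}
\newcommand{\Ew}[1]{\bbE^{\rm w}_{#1}}
\newcommand{\Pf}{\Phi^{\rm f}}
\newcommand{\Pw}{\Phi^{\rm w}}
\newcommand{\av}[1]{\langle #1\rangle}

\title[Gibbs states without translation invariance]{Gibbs states of the Ising model\\ without translation invariance}
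\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a finite range Ising ferromagnet on $\Z^d$, $d\ge2$, at any $\gb>\gb_c$. We show that the energy of an arbitrary Gibbs state in a large box of side $n$ exceeds that of the pure phases by an amount comparable to $n^{d-1}$ times its total variation distance to the segment $[\mu^-,\mu^+]$. This extends Bodineau's classification of the translation invariant states to a two-sided estimate for all Gibbs states. The upper bound comes from a coupling. Under any boundary condition, the spins agree, up to $O(n^{d-1})$ errors, with a sample of $\mu^+$ flipped on an independent set of perimeter $O(n^{d-1})$. Both results allow inhomogeneous coupling constants. For homogeneous ones, we deduce that translating any Gibbs state costs a relative entropy $O(n^{d-2})$.
\end{abstract}

\maketitle

\section{Introduction}

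Every Gibbs state of the Ising model is a unique mixture of extremal ones \cite{Ge}. Below the critical temperature the pure phases $\mu^+$ and $\mu^-$ are two distinct extremal states, and one would like to know what the others look like. For the nearest neighbor model on $\Z^2$ there are no others, by the theorem of Aizenman and Higuchi \cite{A,H}. A finite volume version is in \cite{CV}, and more general interactions are treated at low temperature in \cite{DS}. For $d\ge3$, Dobrushin \cite{D} constructed low temperature states containing an interface. Jiang and Lang \cite{JL} recently showed that for $d\ge4$ such states exist at all $\gb>\gb_c$. No complete list of the extremal states of the nearest neighbor model is known when $d\ge3$.

The translation invariant states are well understood: they belong to the segment $[\mu^-,\mu^+]$. This was proved at low temperature by Gallavotti and Miracle-Sol\'e \cite{GM}, and outside a countable set of temperatures by Lebowitz \cite{L}. Bodineau \cite{B2} obtained it for all $\gb\ne\gb_c$, by showing that the free and wired FK measures have the same percolation probability. The critical nearest neighbor model was treated in \cite{ADS}. Raoufi \cite{R} extended the classification to all temperatures and all amenable transitive graphs.

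These results say little about a state $\mu$ which is not invariant. Let $\cE_n(\mu)\ge0$ be the difference between the energies of $\mu$ and $\mu^+$ in the box of radius $n$. Averaging over translations, one deduces from Bodineau's theorem that $\cE_n(\mu)=o(n^d)$. In the other direction, Lebowitz' inequalities show that $\mu\in[\mu^-,\mu^+]$ if $\cE_n(\mu)$ vanishes for every $n$.

\medskip

We close the gap between these two statements. For every $\gb>\gb_c$, each extremal state other than $\mu^\pm$ has $\cE_n$ of exact order $n^{d-1}$, with constants that do not depend on the state. We also describe the finite volume measure with an arbitrary boundary condition, at the level of individual spins, up to an error of surface order. The Hamiltonian need not be translation invariant either. It is enough that its couplings are bounded and dominate those of a supercritical homogeneous model. The statements are in Subsection \ref{sec:results}.

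The closest earlier description of this kind is the $L^1$ theory of phase coexistence \cite{BIV,CP}, which is based on Pisztora's coarse graining \cite{P}. It controls the magnetization on the macroscopic scale, that is, up to errors $o(n^d)$. Our proof needs a coarse graining and a mixing estimate. For the homogeneous nearest neighbor model both are known, with better rates than ours: see \cite{P,B1,S} for the former and \cite{DGR,GPPS} for the latter. We prove them here in the generality we need, using the ideas of Lebowitz and Pfister \cite{LP} on surface tension and of Bodineau \cite{B1,B2} on weak boundary fields. The lower bound on $\cE_n$ is modeled on the density estimates for minimal surfaces and phase field models \cite{CC}.

We do not classify the extremal states in dimension $d\ge3$. We also prove nothing at $\gb_c$, where our first theorem is trivial whenever the Gibbs state is unique.

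\section{Notation and Results}

\subsection{The Ising model}

Let $d\ge2$, let $\|\cdot\|$ be the supremum norm, and set $\gL_n(x)=\{y\in\Z^d:\|y-x\|\le n\}$ and $\gL_n=\gL_n(0)$. Fix an even function $J:\Z^d\to[0,\infty)$ with $J(0)=0$, whose support is finite and generates $\Z^d$. The set of bonds is $\bbE=\{xy:J(x-y)>0\}$. Choose an integer $R$ such that all bonds have length at most $R$, and such that each site $x$ is joined to its $2d$ nearest neighbors by paths of bonds inside $\gL_R(x)$.

For $V\subset\Z^d$, we write $\Ef V$ for the set of bonds with both ends in $V$, and $\Ew V$ for the set of bonds meeting $V$. The boundary $\partial V$ consists of the sites of $V$ joined by a bond to $V^c$.

The coupling constants are arbitrary numbers such that
\begin{equation}\label{eq:J}
J(x-y)\le J_{xy}\le\bar J,\qquad xy\in\bbE,
\end{equation}
where $\bar J<\infty$. The model is \emph{homogeneous} if $J_{xy}=J(x-y)$. For finite $V$ and $\eta\in\{\pm1\}^{\Z^d}$, the measure $\mu^\eta_V$ is carried by the configurations equal to $\eta$ outside $V$, and
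\[
\mu^\eta_V(\gs)\propto\exp\Big(\gb\sum_{xy\in\Ew V}J_{xy}\gs_x\gs_y\Big).
\]
The Gibbs states are the measures with these conditional distributions, and $\mu^\pm$ are the limits of $\mu^\pm_V$.

Let $m^*=m^*(\gb)$ and $\gb_c$ be the spontaneous magnetization and the critical point of the homogeneous model. \emph{We assume throughout that $\gb>\gb_c$.} The constants $c,C>0$ depend only on $d,J,\bar J,\gb$ and may change from line to line. By Griffiths' inequalities,
\[
m_x:=\mu^+(\gs_x)\ge m^*>0,\qquad \mu^+(\gs_x\gs_y)\ge(m^*)^2 .
\]

Besides the Griffiths and FKG inequalities, we use three facts about finite ferromagnets with external fields $(h_x)$. We write $\gs_A=\prod_{x\in A}\gs_x$.
\begin{itemize}
\item \emph{GHS inequality} \cite{GHS}. If $h\ge0$, then $\partial_{h_x}\partial_{h_y}\av{\gs_z}\le0$.
\item \emph{Lee--Yang theorem} \cite{LY}. The partition function is nonzero if each $h_x$ either vanishes or has positive real part. (Vanishing fields are allowed by Hurwitz' theorem.)
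\item \emph{Lebowitz' inequality} \cite{L}. If $\av\cdot$ and $\av\cdot'$ have the same couplings and their fields satisfy $|h'_x|\le h_x$, then
\begin{equation}\label{eq:Leb}
\av{\gs_A\gs_B}-\av{\gs_A\gs_B}'\ge\big|\av{\gs_A}\av{\gs_B}'-\av{\gs_A}'\av{\gs_B}\big|.
\end{equation}
\end{itemize}
Averaging over boundary conditions and passing to the limit, \eqref{eq:Leb} also holds when $\av\cdot=\mu^+$ and $\av\cdot'$ is any Gibbs state $\mu$. Set
\[
\delta_\mu(x,y)=\mu^+(\gs_x\gs_y)-\mu(\gs_x\gs_y)\ge0 .
\]
With $A=\{x,z\}$ and $B=\{x,z'\}$, the inequality shows that the ratio $\mu(\gs_x\gs_z)/\mu^+(\gs_x\gs_z)$ changes by at most $(m^*)^{-4}\delta_\mu(z,z')$ when $z$ is replaced by $z'$. Hence, for any path of bonds $\gamma$ from $x$ to $y$,
\begin{equation}\label{eq:path}
\delta_\mu(x,y)\le C\sum_{zz'\in\gamma}\delta_\mu(z,z').
\end{equation}

\subsection{The random cluster measure}\label{sec:FK}

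We refer to \cite{Gr} for the basic theory. Let $F\subset\bbE$ be finite and let $\xi$ be a partition of the endpoints of its bonds. For $\omega\in\{0,1\}^F$, set
\[
\Phi^\xi_F(\omega)\propto2^{k^\xi(\omega)}\prod_{b\in F}p_b^{\omega_b}(1-p_b)^{1-\omega_b},\qquad p_b=1-e^{-2\gb J_b}.
\]
Here $k^\xi(\omega)$ counts the open clusters after each class of $\xi$ has been wired into a single point. We call any such measure \emph{an FK measure on $F$}. The notation $x\lra y$ refers to paths of open bonds and does not use the wirings.

FK measures satisfy the FKG inequality, and they increase with $\xi$ and with the couplings. Given the bonds outside $F'\subset F$, the law on $F'$ is an FK measure. So an estimate valid for all FK measures on $F'$ also holds conditionally on the other bonds. In particular, each bond has a conditional probability in $[c,1-c]$ of being open (finite energy).

We write $\Pf_V$ for the measure on $\Ef V$ with no wiring, and $\Pw_V$ for the measure on $\Ew V$ with $V^c$ wired. Their infinite volume limits are $\Pf$ and $\Pw$, and $\Pw(x\lra\infty)=m_x$.

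In the Edwards--Sokal coupling, given $\gs$, each bond $b$ whose ends carry equal spins is opened independently with probability $p_b$. If $\gs$ has law $\mu^\eta_V$, the bonds of $\Ew V$ have law $\Pw_V(\,\cdot\mid\cD)$, where $\cD$ is the event that no open path joins two opposite spins of $V^c$.

Now let $\gs$ be distributed as a Gibbs state $\mu$, and let $\bP$ be the law of $(\gs,\omega)$. Denote by $\cC^\pm$ the union of the infinite open clusters with spin $\pm1$. Fix a finite $V$ and call \emph{outer clusters} the clusters in $V^c$ of the open bonds outside $\Ew V$. Let $A^\pm$ be the set of sites of $\partial(V^c)$ lying in an infinite outer cluster with spin $\pm1$.

Condition on the bonds outside $\Ew V$ and on $A^\pm$, and apply the DLR equation in a box containing all the finite outer clusters adjacent to $V$. One finds that the bonds of $\Ew V$ have law
\begin{equation}\label{eq:cond}
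\Phi^\xi_{\Ew V}(\,\cdot\mid A^+\not\lra A^-),\qquad\text{and}\qquad\Phi^\xi_{\Ew V}(A^+\not\lra A^-)\ge e^{-C|A^-|}.
\end{equation}
Here $\xi$ wires each finite outer cluster, and wires $A^+\cup A^-$ into one class. Paths may use the open bonds outside $\Ew V$. The lower bound follows by closing the bonds between $A^-$ and $V$. One also finds that the finite clusters of $\omega$ carry independent uniform spins.

The conditioning event in \eqref{eq:cond} is decreasing, so $\omega$ is dominated by $\Pw_V$ on $\Ew V$. Letting $V\uparrow\Z^d$, we see that $\bP(x\lra\infty)\le m_x$, and that the event ``$x\lra y$, or both $x\lra\infty$ and $y\lra\infty$'' has probability at most $\mu^+(\gs_x\gs_y)$. Consequently
\begin{align}
m_x-\mu(\gs_x)&\ge2\,\bP(x\in\cC^-),\label{eq:one}\\
\delta_\mu(x,y)&\ge2\,\bP(x\in\cC^+,y\in\cC^-)+2\,\bP(x\in\cC^-,y\in\cC^+).\label{eq:two}
\end{align}

\subsection{Results and consequences}\label{sec:results}

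The excess energy of a Gibbs state $\mu$ is
\[
\cE_n(\mu)=\sum_{xy\in\Ef{\gL_n}}J_{xy}\big(\mu^+(\gs_x\gs_y)-\mu(\gs_x\gs_y)\big).
\]
Let $\alpha(\mu)$ be the weight of the states other than $\mu^\pm$ in the extremal decomposition of $\mu$. Equivalently, $\alpha(\mu)$ is the total variation distance from $\mu$ to $[\mu^-,\mu^+]$.

\begin{thm}\label{thm:main}
Let $d\ge2$ and $\gb>\gb_c$, and assume \eqref{eq:J}. There are $c,C>0$ such that every Gibbs state $\mu$ satisfies
\[
c\,\alpha(\mu)\le\liminf_{n\to\infty}\frac{\cE_n(\mu)}{n^{d-1}}\le\sup_{n\ge1}\frac{\cE_n(\mu)}{n^{d-1}}\le C\,\alpha(\mu).
\]
\end{thm}

The upper bound comes from the following finite volume result.

\begin{thm}\label{thm:coupling}
Under the same assumptions there is $C$ with the following property. For every $n\ge1$ and every boundary condition $\eta$, there is a random triple $(\gs,\gs^+,\chi)$ such that $\gs$ has law $\mu^\eta_{\gL_n}$, $\gs^+$ has law $\mu^+$, the field $\chi\in\{\pm1\}^{\gL_n}$ is independent of $\gs^+$, and
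\begin{equation}\label{eq:coupling}
\bE\,\#\{x\in\gL_n:\gs_x\ne\chi_x\gs^+_x\}+\bE\,\#\{xy\in\Ef{\gL_n}:\chi_x\ne\chi_y\}\le Cn^{d-1}.
\end{equation}
The same holds with $\mu^\eta_{\gL_n}$ replaced by any Gibbs state.
\end{thm}

The left side of \eqref{eq:coupling} is at least $c\,\cE_n(\mu)$ when $\gs$ has law $\mu$. By Theorem \ref{thm:main}, the order $n^{d-1}$ is therefore optimal for every Gibbs state outside $[\mu^-,\mu^+]$. Here are some consequences of the two theorems and their proofs.

\medskip\noindent
$\bullet$ {\bf Mixtures of the pure phases.}
A Gibbs state belongs to $[\mu^-,\mu^+]$ if and only if $\cE_n(\mu)=o(n^{d-1})$ along some subsequence. If the model is homogeneous and $\mu$ is translation invariant, then $\cE_n(\mu)$ is either zero or of order $n^d$. The upper bound excludes the second case, and we recover the classification of \cite{B2}.

\medskip\noindent
$\bullet$ {\bf Free and wired measures.}
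The identity $\Pf(x\lra\infty)=\Pw(x\lra\infty)$, which is the main theorem of \cite{B2}, holds at every site for all couplings satisfying \eqref{eq:J}. Proposition \ref{pro:mix} gives it with a rate of convergence.

\medskip\noindent
$\bullet$ {\bf Local observables.}
Let $k\ge1$ and $\lambda_x=\bP(\chi_x=1)$. On $\gL_k(x)$, the field $\chi_x\gs^+$ has law $\lambda_x\mu^++(1-\lambda_x)\mu^-$. It equals $\gs$ there unless one of the defects counted in \eqref{eq:coupling} lies in $\gL_{k+R}(x)$. Thus the total variation distance on $\gL_k(x)$ between $\mu^\eta_{\gL_n}$ and $[\mu^-,\mu^+]$, averaged over $x\in\gL_n$, is at most $Ck^d/n$, uniformly in $\eta$.

\medskip\noindent
$\bullet$ {\bf A gap in the average magnetization.}
Every extremal Gibbs state $\nu\ne\mu^+$ satisfies
\begin{equation}\label{eq:gap}
\liminf_{n\to\infty}\frac1{|\gL_n|}\sum_{x\in\gL_n}\big(m_x-\nu(\gs_x)\big)\ge c .
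\end{equation}
In particular, the minus phase can never be confined to a slab, a paraboloid or a sufficiently narrow cone.

\medskip\noindent
$\bullet$ {\bf The entropy of a translation.}
Let $\tau_v\mu$ be the law of $(\gs_{x+v})_x$ under $\mu$, and let $H_n$ denote the relative entropy of the restrictions to $\gL_n$. Any two Gibbs states satisfy $H_n=O(n^{d-1})$. For translates one gains a factor $n$.

\begin{cor}\label{cor:entropy}
In the homogeneous model with $\gb>\gb_c$, every Gibbs state $\mu$ satisfies
\[
H_n(\tau_v\mu\mid\mu)\le C\|v\|\,n^{d-2},\qquad v\in\Z^d,\quad n\ge\max(\|v\|,R).
\]
In particular, for $d=2$ all Gibbs states belong to $[\mu^-,\mu^+]$.
\end{cor}

The last assertion is the conclusion of the Aizenman--Higuchi theorem, obtained here without planarity. The corollary and \eqref{eq:gap} are proved in Subsection \ref{sec:conclusion}.

\section{Proof of Theorems \ref{thm:main} and \ref{thm:coupling}}

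The proof starts from long range order in boxes with free boundary conditions. This gives a coarse graining (Subsection \ref{sec:renorm}) and, through the GHS inequality, a mixing estimate (Subsection \ref{sec:mix}). To build the coupling, we explore the bad blocks attached to the boundary. They are of surface order in number, and each unexplored region is close to a pure phase (Subsection \ref{sec:coupling}). For the lower bound, we show that a phase which is present at all has positive density (Subsection \ref{sec:density}).

\subsection{Renormalization}\label{sec:renorm}

A \emph{box} is a product of $d$ integer intervals, and its \emph{sides} are their cardinalities. We write $Q^R$ for the $R$-neighborhood of a box $Q$. All the estimates below are uniform under translations.

\begin{pro}\label{pro:LRO}
There are $c>0$ and $\ell_0$ such that, if $\ell\ge\ell_0$ and all the sides of the box $Q$ lie in $[\ell,\ell^3]$, then
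\[
\Pf_{Q^R}(a\lra b)\ge c\qquad\text{for all }a,b\in Q .
\]
\end{pro}

This is proved in Section \ref{sec:LRO}. We apply it in two geometries. For each $e\in\{\pm e_1,\dots,\pm e_d\}$, fix a vector $v_e$ with $J(v_e)>0$ and $v_e\cdot e\ge1$.

\begin{lem}\label{lem:shell}
Let $\ell$ be large and $\ell\le r\le\ell^{5/2}$. Set
\[
S=\Ef{\gL_{r+\ell}}\setminus\Ef{\gL_r},\qquad Q_e=\{x\in\gL_{r+\ell-R}:x\cdot e>r+R\}.
\]
Under any FK measure on $S$, two given sites of $\partial\gL_r\cup\bigcup_eQ_e$ are connected with probability at least $c$.
\end{lem}

\begin{proof}
Proposition \ref{pro:LRO} applies to each $Q_e$, and $\Ef{Q_e^R}\subset S$. The boxes $Q_e$ and $Q_{e'}$ intersect unless $e'=-e$. A site $a\in\partial\gL_r$ has a bond to some $a'$ with $a'\cdot e>r$ for some $e$. The path $a,a',a'+v_e,\dots,a'+Rv_e$ lies in $S$ and ends in $Q_e$. The claim follows from the FKG inequality and finite energy.
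\end{proof}

Let $K$ be a large integer. A site $x$ is \emph{$K$-long}, or simply \emph{long}, if $x\lra\gL_K(x)^c$. The \emph{core} of a box $Q$ is $Q^\circ=\{x:\gL_{2K}(x)\subset Q\}$.

Let $B$ and $B'=B+20Ke$ be two cubes of side $20K$ sharing a face. In the layer of $B'$ adjacent to $B$, fix a set $T(B,B')$ of $N=\lfloor\sqrt K\rfloor$ sites, within distance $3K$ of the center of that layer and at mutual distances at least $3\sqrt K$. We call them \emph{gates}. A site of $B^\circ$ or $(B')^\circ$ which is connected to a gate is long.

\begin{lem}\label{lem:gates}
There is $c_1>0$ such that, for $K$ large, each of the following random sets dominates a Bernoulli subset of $T(B,B')$ of density $c_1$:
\begin{enumerate}
\item[(a)] the gates connected to $B^\circ$, under any FK measure on $\Ew B$;
\item[(b)] the gates connected to $(B')^\circ$, under any FK measure on $\Ef{B'}$.
\end{enumerate}
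\end{lem}

\begin{proof}
To a gate $a$ associate the tube of sites within distance $\sqrt K$ of the line $a+\Z e$. These tubes are disjoint. Let $Q$ be the box of sites $x$ within distance $\sqrt K-R$ of this line and such that $R<(a-x)\cdot e\le10K$. Then $Q^R$ lies in $B$ and in the tube, and $Q$ meets $B^\circ$. The path $a,a-v_e,\dots,a-(R+1)v_e$ uses bonds of $\Ew B$ in the tube and ends in $Q$.

By Proposition \ref{pro:LRO}, FKG and finite energy, $a$ is connected to $B^\circ$ within its tube with probability at least $c_1$, whatever the bonds in the other tubes are. This proves (a). For (b), reverse the signs of $e$ and $v_e$.
\end{proof}

Let $\cU_K(Q)$ be the event that
\begin{itemize}
\item every cube of side $K$ contained in $Q^\circ$ contains a long site, and
\item all the long sites of $Q^\circ$ are connected to each other within $Q$.
\end{itemize}
It depends only on the bonds of $\Ef Q$.

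\begin{pro}\label{pro:U}
Let $K$ be large and let $Q$ be a box with sides in $[10K,K^3]$. Under any FK measure on $\Ef Q$, the event $\cU_K(Q)$ has probability at least $1-e^{-c\sqrt K}$.
\end{pro}

\begin{proof}
We use the classical argument of repeated trials in disjoint layers, as in \cite{P}. Put $k=\lfloor K/10\rfloor$ and $\ell=\lfloor\sqrt K\rfloor$. It is enough that for every $z\in Q^\circ$:
\begin{enumerate}
\item[(i)] $\gL_k(z)$ contains a long site;
\item[(ii)] any two long sites of $\gL_{2k}(z)$ are connected within $\gL_K(z)$.
\end{enumerate}
Indeed, two long sites of $Q^\circ$ can then be joined by moving $z$ along a nearest neighbor path from one to the other.

For (i), take $c\sqrt K$ boxes with one side $K+2$ and the other sides $\ell$, each with a corner in $\gL_k(z)$, whose $R$-neighborhoods are disjoint subsets of $\gL_{2K}(z)$. By Proposition \ref{pro:LRO}, each provides a long site in $\gL_k(z)$ with conditional probability at least $c$.

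For (ii), fix $a,b\in\gL_{2k}(z)$ and let $V_j=\gL_{2k+j\ell}(z)$ for $0\le j\le k/\ell$. Let $E_j$ be the event that, within $V_j$, both $a$ and $b$ are connected to $\partial V_j$ but not to each other. These events are nested, and they all occur if the pair $a,b$ violates (ii). Given a configuration of $\Ef{V_j}$ in $E_j$, Lemma \ref{lem:shell} shows that $E_{j+1}$ has probability at most $1-c$.

A union bound over $z,a,b$ completes the proof.
\end{proof}

\subsection{Free and wired boundary conditions}\label{sec:mix}

As in \cite{B2}, we regard a large cluster outside a box as a weak boundary field. The GHS inequality will show that this field closes a fixed fraction of the gap between the free and wired measures. We write $\eps_n$ for quantities of the form $C\exp(-cn^{1/4})$.

\begin{pro}\label{pro:mix}
For all $x\in\Z^d$ and $n\ge1$,
\[
\mu^+_{\gL_{3n}(x)}(\gs_x)-\eps_n\le\Pf_{\gL_{3n}(x)}\big(x\lra\gL_n(x)^c\big)\le\Pf(x\lra\infty)+\eps_n .
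\]
\end{pro}

Since $\Pf(x\lra\infty)\le m_x\le\mu^+_{\gL_{3n}(x)}(\gs_x)$, all these quantities are within $2\eps_n$ of $m_x$.

\begin{proof}
Take $x=0$ and $n$ large. On $\cU_K(\gL_{10K})$, the origin is $2K$-long as soon as it is $K$-long. Applying Proposition \ref{pro:U} with $K=2^in$, $i\ge0$, gives the second inequality.

For the first, let $K=\lfloor\sqrt n\rfloor$, $\ell=30K$ and
\[
w_j=\Pf_{\gL_j}(0\lra\gL_n^c),\qquad\bar m=\mu^+_{\gL_{3n}}(\gs_0).
\]
We claim that there is a constant $\lambda>0$ such that
\begin{equation}\label{eq:rec}
w_{j+\ell}\ge(1-\lambda)w_j+\lambda\bar m-\eps_n,\qquad2n\le j\le3n-\ell .
\end{equation}
Iterating this $\lfloor n/\ell\rfloor$ times, and using that $w_j$ increases with $j$, proves the proposition.

For $A\subset\partial\gL_j$, let $g(A)$ be the mean of $\gs_0$ for the Ising model on the graph $(\gL_j,\Ef{\gL_j})$ with the spins of $A$ fixed to $+1$. This is also the FK probability of $\{0\lra A\}$ when $A$ is wired. The function $g$ is increasing and $g(\partial\gL_j)\ge\bar m$. By the GHS inequality it is submodular: $g(A\cup\{a\})-g(A)$ decreases with $A$.

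Let $B'\subset\gL_j$ be a cube of side $20K$ resting on the middle of a face of $\gL_j$. Let $B$ be the adjacent cube outside $\gL_j$, and let $T=T(B,B')\subset\partial\gL_j$. Under $\Pf_{\gL_{j+\ell}}$, let $A$ be the set of sites of $\partial\gL_j$ connected to $B^\circ$ by open bonds of $S=\Ef{\gL_{j+\ell}}\setminus\Ef{\gL_j}$. On $\cU_K(B)$, all the sites of $A$ are connected to each other in $S$. Conditioning on the bonds of $S$, we get
\begin{equation}\label{eq:m1}
w_{j+\ell}\ge\bE\,g(A)-\eps_n .
\end{equation}

Enumerate $\partial\gL_j\setminus T$ as $a_1,a_2,\dots$ and set $T^i=T\cup\{a_1,\dots,a_i\}$. Submodularity gives
\[
g(A)-g(A\cap T)\ge\sum_i\mathbf 1_{\{a_i\in A\}}\big(g(T^i)-g(T^{i-1})\big).
\]
By Lemma \ref{lem:shell}, $\bP(a_i\in A)\ge\lambda$ for a constant $\lambda>0$, which we take smaller than $c_1/2$. Therefore
\begin{equation}\label{eq:m2}
\bE\,g(A)\ge\bE\,g(A\cap T)+\lambda\big(\bar m-g(T)\big).
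\end{equation}

Let $T_p$ be a Bernoulli subset of $T$ of density $p$, and let $G(p)=\bE\,g(T_p)$. The function $G$ is increasing. It is also concave, because $G''$ is a sum of averages of mixed second differences of $g$. By Lemma \ref{lem:gates}(a),
\begin{equation}\label{eq:m3}
\bE\,g(A\cap T)\ge G(c_1)\ge(1-\lambda)G(c_1/2)+\lambda g(T).
\end{equation}

Finally, sample $\Pf_{\gL_j}$ independently of $T_{c_1/2}$. By Lemma \ref{lem:gates}(b), some gate in $T_{c_1/2}$ is connected to $(B')^\circ$, except with probability at most $(1-c_1^2/2)^N$. If in addition $\cU_K(\gL_j)$ holds and $0\lra\gL_n^c$, this gate is connected to $0$. Hence
\begin{equation}\label{eq:m4}
G(c_1/2)\ge\bE\,\Pf_{\gL_j}(0\lra T_{c_1/2})\ge w_j-\eps_n .
\end{equation}
Together, \eqref{eq:m1}--\eqref{eq:m4} give \eqref{eq:rec}.
\end{proof}

\subsection{The coupling}\label{sec:coupling}

Tile $\Z^d$ by the cubes $B_y=20Ky+\{0,\dots,20K-1\}^d$, and call the indices $y\in\Z^d$ \emph{blocks}. Two blocks are \emph{$*$-adjacent} if $\|y-y'\|=1$. Let $\widehat B_y=\bigcup_{\|z-y\|\le1}B_z$. The block $y$ is \emph{good} if
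\begin{enumerate}
\item[(G1)] $\cU_K(\widehat B_y)$ holds;
\item[(G2)] whenever $B_z\subset\widehat B_y$ shares a face with $B_{z'}\not\subset\widehat B_y$, at least $c_1N/2$ gates of $T(B_z,B_{z'})$ are connected to $B_z^\circ$ by open bonds of $\Ew{B_z}$.
\end{enumerate}
Otherwise $y$ is \emph{bad}. This depends only on the bonds meeting $\widehat B_y$.

The \emph{main cluster} of a good block $y$ is the cluster containing the long sites of $\widehat B_y^\circ$. It contains every long site of $B_y$, and it meets each of the $3^d$ cubes of $\widehat B_y$. Two $*$-adjacent good blocks $y,y'$ have the same main cluster, since both contain the long sites of $B_y^\circ$.

By Proposition \ref{pro:U} and Lemma \ref{lem:gates}, the probability of being bad tends to $0$ as $K\to\infty$, uniformly over FK measures. Blocks at distance at least $4$ depend on disjoint sets of bonds. So for $K$ large, under any FK measure containing the relevant bonds,
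\begin{equation}\label{eq:Peierls}
\Phi(\text{$s$ given blocks are all bad})\le e^{-\kappa s},\qquad\kappa=3^d+2 .
\end{equation}
We fix $K$ so large that \eqref{eq:Peierls} holds and that the comparison with Bernoulli percolation in Step 3 below applies.

We shall use three standard facts.
\begin{enumerate}
\item[(F1)] There are at most $2^{3^ds}$ sets of $s$ blocks which contain a given set and have all their $*$-components meeting it.
\item[(F2)] If $D$ is finite and both $D$ and $D^c$ are $*$-connected, then the set of blocks of $D$ which are $*$-adjacent to $D^c$ is $*$-connected \cite{DP,T}.
\item[(F3)] Suppose that each variable of a $\{0,1\}$-valued field equals $1$ with probability at least $1-\epsilon$, given the variables beyond a fixed distance. Then the field dominates a Bernoulli field whose density tends to $1$ as $\epsilon\to0$ \cite{LSS}.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm:coupling}]
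Consider the Edwards--Sokal coupling of $\mu^\eta_{\gL_n}$. Bonds outside $\Ew{\gL_n}$ are regarded as closed.

\medskip\noindent\emph{Step 1: the exploration.}
Let $\cS_0=\{y:\widehat B_y\not\subset\gL_n\}$. This set is $*$-connected. Let $\cS$ be the union of $\cS_0$ and of the $*$-connected sets of bad blocks attached to it, and put $s=|\cS\setminus\cS_0|$.

Each $*$-component of $\cS\setminus\cS_0$ contains one of the $O(n^{d-1})$ blocks which are $*$-adjacent to $\cS_0$ and outside it. By (F1) and \eqref{eq:Peierls}, $\Pw_{\gL_n}(e^s)\le\exp(Cn^{d-1})$. Closing the boundary bonds shows that $\Pw_{\gL_n}(\cD)\ge\exp(-Cn^{d-1})$. Jensen's inequality then gives
\begin{equation}\label{eq:size}
\bE\,s\le\log\frac{\Pw_{\gL_n}(e^s)}{\Pw_{\gL_n}(\cD)}\le Cn^{d-1}.
\end{equation}

Let $\bar\cS$ be the union of $\cS$ and its $*$-neighbors. The blocks of $\bar\cS\setminus\cS$ are good. Set
\[
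U=\bigcup_{y\in\bar\cS}B_y,\qquad W=\bigcup_{y\in\bar\cS}\widehat B_y,\qquad\Omega=\Z^d\setminus W\subset\gL_n .
\]
Call the bonds meeting $W$ \emph{revealed}. The remaining bonds are those of $\Ef\Omega$. The event that $\cS$ takes a given value depends only on the corresponding revealed bonds. A site is \emph{frozen} if it lies in $U$ or is joined to $U$ by open revealed bonds. Let $\cF$ be the $\gs$-field generated by $\cS$, the revealed bonds and the frozen spins.

Let $D$ be a $*$-component of $\cS^c$. Its complement is $*$-connected, so $D\cap\bar\cS$ is $*$-connected by (F2). The blocks of $D\cap\bar\cS$ therefore share one main cluster. Define $\chi$ on $\bigcup_{y\in D}B_y$ to be the spin of this cluster, and set $\chi=1$ on the cubes of $\cS$. The field $\chi$ is $\cF$-measurable. It can change only along bonds meeting a cube of $\cS$. By \eqref{eq:size}, the second term of \eqref{eq:coupling} is at most $Cn^{d-1}$.

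\medskip\noindent\emph{Step 2: the conditional law.}
We claim that $\gs_z=\chi_z$ for every frozen $z\in\Omega$. Take an open path from $U$ to $z$, and let $x\in B_y$ be its last site in $U$. After $x$, the path visits a $*$-connected set of blocks outside $\bar\cS$, which lies in a single component $D$. Since $y$ is $*$-adjacent to one of them, $y\in D\cap\bar\cS$. The site $x$ is long because $z\notin\widehat B_y$. Hence $x$ belongs to the main cluster of $y$, and the claim follows.

The field $\chi$ is constant along every bond which does not meet $U$. In particular it is constant along the bonds of $\Ef\Omega$, and on each unfrozen cluster of open revealed bonds. Given $\cF$, the pair $(\chi\gs,\omega)$ on $\Omega$ is thus the Edwards--Sokal coupling of a ferromagnet in which some sites are identified and the frozen sites are fixed to $+1$. It follows that the conditional law of $\omega$ is an FK measure on $\Ef\Omega$, and that
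\begin{equation}\label{eq:frozen}
\bE(\chi_x\gs_x\mid\cF)=\bP(x\text{ is connected to a frozen site}\mid\cF),\qquad x\in\Omega .
\end{equation}
Moreover, no revealed bond meets $\Omega'=\{x:\gL_R(x)\subset\Omega\}$. By the Markov property and FKG, the conditional law of $\chi\gs$ on $\Omega'$ is dominated by $\mu^+_{\Omega'}$.

\medskip\noindent\emph{Step 3: the conditional magnetization.}
Let $r$ be the distance from $x\in\Omega$ to $W$. We show that
\begin{equation}\label{eq:magn}
\bE(\chi_x\gs_x\mid\cF)\ge m_x-\eps_r .
\end{equation}
We may assume that $r$ is large. All probabilities in this step are conditional on $\cF$.

First suppose that $B_z\subset\Omega$ shares a face with $B_{z'}\subset W$. Then $B_{z'}\subset\widehat B_y$ for some $y\in\bar\cS$. If $y$ were in $\cS$, we would have $z'\in\bar\cS$ and hence $B_z\subset W$. So $y$ is good. By (G1) and (G2), at least $c_1N/2$ gates of $T(B_{z'},B_z)$ are frozen.

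Call a block $z$ with $B_z\subset\Omega$ \emph{open} if the following holds for every cube $B_{z'}$ sharing a face with $B_z$:
\begin{itemize}
\item if $B_{z'}\subset\Omega$, then $\cU_K(B_z\cup B_{z'})$ occurs;
\item if $B_{z'}\subset W$, then a frozen gate of $T(B_{z'},B_z)$ is connected to $B_z^\circ$ within $B_z$.
\end{itemize}
Declare all other blocks open. By Proposition \ref{pro:U}, Lemma \ref{lem:gates}(b) and (F3), the open blocks dominate a Bernoulli percolation whose density is close to $1$ when $K$ is large.

Put $k=\lfloor r/20\rfloor$. By the Peierls argument, with probability at least $1-Ce^{-cr}$ there is an infinite nearest neighbor path of open blocks starting from a cube contained in $\gL_{2k}(x)$. Follow it until it leaves $\Omega$. The long sites in the cores of the successive cubes are connected to each other, and those of the last cube are connected to a frozen gate. Thus some site $x'\in\gL_{2k}(x)$ is connected to a frozen site adjacent to $W$. In particular $x'$ is $k$-long.

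By Proposition \ref{pro:mix}, $x$ is $k$-long with probability at least $m_x-\eps_r$. By Proposition \ref{pro:U}, the event $\cU_k(\gL_{10k}(x))$ has probability at least $1-\eps_r$. When all these events occur, $x\lra x'$. Now \eqref{eq:magn} follows from \eqref{eq:frozen}.

\medskip\noindent\emph{Step 4: construction of $\gs^+$.}
On $\Omega'$, the measure $\mu^+_{\Omega'}$ dominates both $\mu^+$ and the conditional law of $\chi\gs$. Given $\cF$, we can therefore construct $\bar\gs$ with law $\mu^+_{\Omega'}$ and $\gs^+$ with law $\mu^+$ such that $\chi\gs\le\bar\gs$ and $\gs^+\le\bar\gs$ on $\Omega'$. The conditional law of $\gs^+$ is always $\mu^+$, so $\gs^+$ is independent of $\chi$.

For $x\in\Omega'$ at distance $r$ from $W$, Proposition \ref{pro:mix} gives $\mu^+_{\Omega'}(\gs_x)\le m_x+\eps_r$. With \eqref{eq:magn},
\[
\bP(\gs_x\ne\chi_x\gs^+_x\mid\cF)\le\tfrac12\bE(\bar\gs_x-\chi_x\gs_x\mid\cF)+\tfrac12\bE(\bar\gs_x-\gs^+_x\mid\cF)\le\eps_r .
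\]
After adjusting the constant, the final bound holds for every $x\in\gL_n$. Since $\sum_rr^{d-1}\eps_r<\infty$, its sum over $x\in\gL_n$ is at most $C|W\cap\gL_{n+1}|\le C(n^{d-1}+s)$. In view of \eqref{eq:size}, this proves \eqref{eq:coupling}.

For a Gibbs state, average this construction over $\eta$. The law of $\gs^+$ given $(\eta,\chi)$ is $\mu^+$, so independence is preserved.
\end{proof}

\subsection{Density of the two phases}\label{sec:density}

\begin{pro}\label{pro:density}
There is $c>0$ such that for every Gibbs state, almost surely, either $\cC^-=\emptyset$ or
\[
\liminf_{n\to\infty}n^{-d}\,|\cC^-\cap\gL_n|\ge c .
\]
The same holds for $\cC^+$.
\end{pro}

\begin{proof}
Let $X$ be the set of blocks $y$ such that $B_y$ meets $\cC^-$. If $y\in X$ is good, its main cluster lies in $\cC^-$, so all the $*$-neighbors of $y$ belong to $X$. Let $\Delta_r$ be the set of blocks with $\|y\|\le r$, and put
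\[
k_r=|X\cap(\Delta_{r+1}\setminus\Delta_{r-1})|,\qquad L_r=|\Delta_{r+1}\setminus\Delta_{r-1}| .
\]
We first prove that almost surely, for all large $r$,
\begin{equation}\label{eq:iso}
|X\cap\Delta_r|^{\frac{d-1}d}\le C\,k_r\log(eL_r/k_r),
\end{equation}
where the right side is $0$ if $k_r=0$.

Let $Y$ be a $*$-component of $X\cap\Delta_r$. It meets the layer $\{\|y\|=r\}$, because the clusters of $\cC^-$ are infinite. This settles the case $k_r=0$. Let $\Gamma_Y$ be the set of blocks of $Y$ which are $*$-adjacent to the infinite $*$-component of $Y^c$. It has the following properties.
\begin{itemize}
\item It is $*$-connected, by (F2) applied to $Y$ with its holes filled, and it meets the layer $\{\|y\|=r\}$.
\item It has the same projections as $Y$ on the coordinate hyperplanes. So $|\Gamma_Y|\ge|Y|^{(d-1)/d}$, by the Loomis--Whitney inequality.
\item Each of its blocks in $\Delta_{r-1}$ has a $*$-neighbor outside $X$, and is therefore bad.
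\end{itemize}
Let $\Gamma$ be the union of the sets $\Gamma_Y$. Then $|\Gamma|\ge|X\cap\Delta_r|^{(d-1)/d}$, and at most $k_r$ blocks of $\Gamma$ lie in the layer $\{\|y\|=r\}$.

Apply \eqref{eq:cond} with $V=\bigcup_{y\in\Delta_r}B_y$. The state of each block of $\Delta_{r-1}$ depends only on $\Ew V$. On the event $\{k_r=k\}$ we have $|A^-|\le Ck$, and whenever this last inequality holds, the conditional law is at most $e^{Ck}$ times an FK measure. For $1\le k\le L_r$, there are at most $(eL_r/k)^k$ choices for the part of $\Gamma$ in the layer. By (F1) and \eqref{eq:Peierls},
\[
\bP(k_r=k,\ |\Gamma|=s)\le e^{Ck}\,(eL_r/k)^k\,2^{3^ds}\,e^{-\kappa(s-k)}\le\exp\big(Ck\log(eL_r/k)-s\big).
\]
The function $k\log(eL_r/k)$ increases on $[1,L_r]$ and is at least $\log L_r$ there. So, for $C'$ large, the sum of these probabilities over $1\le k\le L_r$ and $s\ge C'k\log(eL_r/k)$ is at most $r^{-2}$. The Borel--Cantelli lemma gives \eqref{eq:iso}.

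Now set $\rho_r=r^{-d}|X\cap\Delta_r|$. There is $r'\in[r,2r-1]$ with $k_{r'}\le2^{d+1}\rho_{2r}r^{d-1}$. If $r$ is large and $\rho_{2r}$ is small, \eqref{eq:iso} at $r'$ yields
\[
\rho_r\le C\big(\rho_{2r}\log(1/\rho_{2r})\big)^{\frac d{d-1}} .
\]
Hence there is a constant $\rho_*>0$ such that, almost surely and for all large $r$, the bound $\rho_{2r}\le\rho_*$ implies $\rho_r\le\rho_{2r}/2$.

Suppose that $\rho_{2^i}\le\rho_*$ for infinitely many $i$. Iterating downwards from these scales gives $\rho_{2^j}=0$ for every large $j$, so that $\cC^-=\emptyset$. Otherwise $\rho_{2^i}>\rho_*$ for all large $i$. Since each cube of $X$ contains a site of $\cC^-$, this gives the density bound.
\end{proof}

\subsection{Conclusion}\label{sec:conclusion}

\begin{proof}[Proof of Theorem \ref{thm:main} and of \eqref{eq:gap}]
The functional $\cE_n$ is affine and nonnegative, and it vanishes at $\mu^\pm$. By the extremal decomposition and Fatou's lemma, it suffices to treat an extremal state $\nu\ne\mu^\pm$.

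In the coupling of Theorem \ref{thm:coupling}, we have $\gs_x\gs_y=\gs^+_x\gs^+_y$ unless $x$, $y$ or the bond $xy$ is counted in \eqref{eq:coupling}. Hence $\cE_n(\nu)\le Cn^{d-1}$.

For the lower bound, let $\nu$ first be any extremal state. Given $\gs$, the event $\{\cC^-\ne\emptyset\}$ has probability $0$ or $1$ by Kolmogorov's law, and this probability is a tail function of $\gs$. So $\bP(\cC^-\ne\emptyset)\in\{0,1\}$. If $\cC^-$ is almost surely empty, the conditioning in \eqref{eq:cond} is void and $\omega$ dominates $\Pf$. By Proposition \ref{pro:mix},
\[
\nu(\gs_x)=\bP(x\lra\infty)\ge\Pf(x\lra\infty)=m_x .
\]
As $\nu$ is dominated by $\mu^+$, this forces $\nu=\mu^+$. Thus $\cC^-\ne\emptyset$ almost surely when $\nu\ne\mu^+$. Now \eqref{eq:gap} follows from \eqref{eq:one}, Proposition \ref{pro:density} and Fatou's lemma.

If $\nu\ne\mu^\pm$, both $\cC^+$ and $\cC^-$ are almost surely nonempty. By \eqref{eq:two}, Proposition \ref{pro:density} and Fatou's lemma, for all large $n$,
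\[
\sum_{x,y\in\gL_{n-R}}\delta_\nu(x,y)\ge4\,\bE\big(|\cC^+\cap\gL_{n-R}|\,|\cC^-\cap\gL_{n-R}|\big)\ge cn^{2d}.
\]
Join $x$ to $y$ by adjusting the coordinates one after the other, and replace each unit step by a path of bonds within distance $R$. Each bond of $\Ef{\gL_n}$ is used at most $Cn^{d+1}$ times in total. By \eqref{eq:path}, the left side above is at most $Cn^{d+1}\cE_n(\nu)$. Therefore $\cE_n(\nu)\ge cn^{d-1}$ for all large $n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:entropy}]
Let $v\ne0$, and take the triple $(\gs,\gs^+,\chi)$ associated with $\mu$ in $\gL_{5n}$. Put $\tilde\gs^+_x=\gs^+_{x-v}$. Since $\mu^+$ is translation invariant and $\chi$ is independent of $\gs^+$, the pair $(\tilde\gs^+,\chi)$ has the same law as $(\gs^+,\chi)$. We can therefore construct $\tilde\gs$ such that $(\tilde\gs,\tilde\gs^+,\chi)$ has the same law as $(\gs,\gs^+,\chi)$.

The field $\gs'_x=\tilde\gs_{x+v}$ has law $\tau_v\mu$. It agrees with $\gs$ at $x$ as soon as
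\[
\gs_x=\chi_x\gs^+_x,\qquad\tilde\gs_{x+v}=\chi_{x+v}\tilde\gs^+_{x+v},\qquad\chi_x=\chi_{x+v}.
\]
By \eqref{eq:coupling}, the expected number of sites of $\gL_{3n}$ where $\gs\ne\gs'$ is at most $C\|v\|n^{d-1}$. So for some $r\in[n,2n]$, the expected number of such sites in $\gL_{r+R}\setminus\gL_r$ is at most $C\|v\|n^{d-2}$.

If two boundary conditions differ at $k$ sites of this layer, the corresponding measures on $\gL_r$ have relative entropy at most $Ck$. The DLR equation and the joint convexity of relative entropy now give
\[
H_n(\tau_v\mu\mid\mu)\le H_r(\tau_v\mu\mid\mu)\le C\|v\|n^{d-2}.
\]

For $d=2$ we conclude by the entropy argument of \cite{BLP}. The bound is uniform in $n$, so $\tau_v\mu$ is absolutely continuous with respect to $\mu$. If $\mu$ is extremal, this implies $\tau_v\mu=\mu$. Every extremal state is thus translation invariant, and equals $\mu^+$ or $\mu^-$ by Theorem \ref{thm:main}.
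\end{proof}

\section{Proof of Proposition \ref{pro:LRO}}\label{sec:LRO}

By monotonicity, we may take the model homogeneous and lower $\gb$ to any value above $\gb_c$. We may therefore assume that $m^*$ is continuous at $\gb$ and that the pressure is differentiable at $\gb$, since this excludes only countably many values. Write $m=m^*(\gb)$.

Let $\mu^{\rm f}_V$ be the Ising measure on the graph $(V,\Ef V)$ and let $\mu^{\rm f}$ be its infinite volume limit. Differentiability implies that the invariant states $\mu^{\rm f}$ and $\mu^+$ have the same energy. As in \cite{L}, \eqref{eq:path} then gives
\begin{equation}\label{eq:free}
\mu^{\rm f}(\gs_x\gs_y)=\mu^+(\gs_x\gs_y)\ge m^2 .
\end{equation}
For a finite set $B$, let $M_B=|B|^{-1}\sum_{x\in B}\gs_x$. The main point is to prove that
\begin{equation}\label{eq:M2}
\liminf_{L\to\infty}\mu^{\rm f}_{\gL_{2L}}\big(M_{\gL_L}^2\big)\ge m^2 .
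\end{equation}

\medskip\noindent{\it A weak boundary field.}
Let $\av\cdot_{\gb',h}$ be the Ising measure on $(\gL_{2L},\Ef{\gL_{2L}})$ at inverse temperature $\gb'$, with the additional weight $\exp(h\sum_{x\in\partial\gL_{2L}}\gs_x)$. For all $\gb',h>0$,
\begin{equation}\label{eq:weak}
\lim_{L\to\infty}\ \min_{x\in\gL_{L+R}}\av{\gs_x}_{\gb',h}=m^*(\gb').
\end{equation}
This is a version of the result of Lebowitz and of Messager, Miracle-Sol\'e and Pfister \cite{MMP} used in \cite{B2}. We recall the argument.

Take any sites $x_L\in\gL_{L+R}$, and let $f_L(h)=\av{\gs_{x_L}}_{\gb',h}$. By the Lee--Yang theorem, $f_L$ is holomorphic on $\{\operatorname{Re}h>0\}$. Adding a field $t$ at $x_L$ shows that $f_L(h)\ne-\coth t$ whenever $\operatorname{Re}t>0$. These values cover the open left half-plane except $-1$. Since $f_L\ge0$ on the positive axis, continuity gives $\operatorname{Re}f_L\ge0$.

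For real $h\ge\gb'\sum_xJ(x)$ and large $L$, monotonicity gives $m^*(\gb')\le f_L(h)\le\mu^+_{\gL_{L/2}}(\gs_0)$, the last measure being taken at $\gb'$. So $f_L(h)\to m^*(\gb')$ for these $h$. Vitali's theorem, applied to the bounded functions $1/(1+f_L)$, extends the convergence to all $h>0$. This proves \eqref{eq:weak}.

\medskip\noindent{\it Proof of \eqref{eq:M2}.}
We adapt the argument of Lebowitz and Pfister \cite{LP}, using small fields in the bulk in place of opposite boundary conditions. Fix $\delta\in(0,m/2)$, and choose $\gb'<\gb$ with $m^*(\gb')>m-\delta$. We shall choose a large integer $k$, then a small $h>0$, and finally let $L\to\infty$.

Let $Q\subset\gL_L$ be a largest cube which can be tiled by cubes of side $k$. Consider two distinct layers of tiles orthogonal to some coordinate axis. Write their sets of sites as $A$ and $A+z$, with $z$ parallel to this axis. Let $a$ be a function equal to a constant $\pm1$ on each tile of $A$, with $a_{x+z}=-a_x$ for $x\in A$, and $a=0$ elsewhere.

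For $b\in[\gb',\gb]$ and $t\ge0$, let $Z^+(b,t)$ and $Z^-(b,t)$ be the partition functions obtained from $\av\cdot_{b,h}$ by adding the weights $\exp(t\sum|a_x|\gs_x)$ and $\exp(t\sum a_x\gs_x)$ respectively. Write $u_x$ and $r_xu_x$ for the corresponding magnetizations, and set
\[
\Psi(b,t)=\log\frac{Z^+(b,t)}{Z^-(b,t)} .
\]
By \eqref{eq:weak} and Griffiths' inequalities, $u_x\ge m-\delta$ on $\gL_{L+R}$ for large $L$. By FKG and spin flip symmetry, $|r_x|\le1$. Therefore
\[
\partial_t\Psi=\sum_x|a_x|\,u_x(1-a_xr_x)\ge(m-\delta)\Big(2|A|-\sum_{x\in A}|r_x-r_{x+z}|\Big).
\]
On the other hand, \eqref{eq:Leb} gives
\[
\partial_b\Psi\ge(m-\delta)^2\sum_{xy\in\Ef{\gL_{L+R}}}J(x-y)\,|r_x-r_y|\ge\frac ck\sum_{x\in A}|r_x-r_{x+z}| .
\]
The last inequality holds because each unit step belongs to at most $k$ of the segments $[x,x+z]$, and can be replaced by a path of bonds within distance $R$. Hence there is a constant $C_1$, independent of $\delta,k,h,L$, such that
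\[
\partial_t\Psi+C_1k\,\partial_b\Psi\ge2(m-\delta)|A| .
\]
From now on let $t=(\gb-\gb')/(C_1k)$. Integrating along the segment from $(\gb',0)$, where $\Psi=0$, to $(\gb,t)$, we obtain
\begin{equation}\label{eq:Psi}
\Psi(\gb,t)\ge2(m-\delta)\,t|A| .
\end{equation}

Choose $j$ with $\mu^+_{\gL_j}(\gs_0)<m+\delta$. If $k$ is large, this inequality persists when a uniform field $t$ is added. By monotonicity, for large $L$ we then have $u_x\le m+\delta$ on $\gL_L$, at $b=\gb$ and for all field strengths up to $t$. Thus $Z^+(\gb,t)\le Z^+(\gb,0)\exp(2(m+\delta)t|A|)$. Combining this with \eqref{eq:Psi},
\[
\Big\langle\exp\Big(t\sum_xa_x\gs_x\Big)\Big\rangle_{\gb,h}=\frac{Z^-(\gb,t)}{Z^+(\gb,0)}\le e^{4\delta t|A|}.
\]

The maximum of $\sum_xa_x\gs_x$ over the $2^{|A|/k^d}$ choices of $a$ is $k^d\sum_{B\subset A}|M_B-M_{B+z}|$, where $B$ runs over the tiles. The density of $\mu^{\rm f}_{\gL_{2L}}$ with respect to $\av\cdot_{\gb,h}$ is at most $\exp(2h|\partial\gL_{2L}|)$. Summing over $a$ and applying Jensen's inequality, we get
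\begin{equation}\label{eq:layers}
\frac{k^d}{|A|}\sum_{B\subset A}\mu^{\rm f}_{\gL_{2L}}\big(|M_B-M_{B+z}|\big)\le4\delta+\frac{\log2}{tk^d}+\frac{2h|\partial\gL_{2L}|}{t|A|}\le6\delta .
\end{equation}
For the last bound, first take $k$ large, noting that $tk^d$ is proportional to $k^{d-1}$ and $d\ge2$. Then take $h$ small, noting that $|A|\ge kL^{d-1}$ and $|\partial\gL_{2L}|\le CL^{d-1}$.

Let $B,B'$ be independent uniform tiles of $Q$. Changing one coordinate at a time, \eqref{eq:layers} shows that the mean of $|M_B-M_{B'}|$ is at most $6d\delta$. Since $M_BM_{B'}\ge M_B^2-|M_B-M_{B'}|$,
\[
\mu^{\rm f}_{\gL_{2L}}(M_Q^2)\ge\min_B\mu^{\rm f}_{\gL_{2L}}(M_B^2)-6d\delta .
\]
By Griffiths' inequalities and \eqref{eq:free}, the minimum is at least $m^2-o(1)$ as $L\to\infty$. As $|Q|/|\gL_L|\to1$ and $\delta$ is arbitrary, \eqref{eq:M2} follows.

\medskip\noindent{\it A giant cluster.}
Given $\delta>0$, choose $j$ with $\mu^+_{\gL_j}(\gs_0)\le m+\delta$. For a box $W$, let $\Theta(W)$ be the number of $j$-long sites in $W$. Given the bonds outside $\Ew{\gL_j(x)}$, the site $x$ is $j$-long with probability at most $m+\delta$. Split $W$ into finitely many sparse sublattices and apply the law of large numbers. This shows that
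\begin{equation}\label{eq:Theta}
\Theta(W)\le(m+2\delta)|W|
\end{equation}
with probability tending to $1$ as the sides of $W$ grow, uniformly over FK measures containing the relevant bonds.

Under $\Pf_{\gL_{2L}}$, let $\rho_1\ge\rho_2\ge\cdots$ be the proportions of $\gL_L$ occupied by the different clusters. The mean of $\sum_i\rho_i^2$ equals $\mu^{\rm f}_{\gL_{2L}}(M_{\gL_L}^2)$. When \eqref{eq:Theta} holds for $W=\gL_L$ and $L$ is large,
\[
\rho_1\le m+2\delta,\qquad\sum_i\rho_i^2\le(m+2\delta)\rho_1+|\gL_j|/|\gL_L| .
\]
Since $\delta$ is arbitrary, \eqref{eq:M2} implies that $\rho_1\to m$ in probability.

\medskip\noindent{\it End of the proof.}
Take $\delta=m/20$ and the corresponding $j$. Call $y\in\Z^d$ \emph{occupied} if
\begin{itemize}
\item some cluster of $\Ef{\gL_{2L}(Ly)}$ contains at least $0.9\,m|\gL_L|$ sites of $\gL_L(Ly)$;
\item $\Theta\big(\gL_L(Ly)\cup\gL_L(Ly')\big)<1.8\,m|\gL_L|$ for each nearest neighbor $y'$ of $y$.
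\end{itemize}
For large $L$, this depends only on $\Ef{\gL_{3L}(Ly)}$. The first event is increasing, and the union in the second has at most $\frac32|\gL_L|$ sites. So the probability of being occupied tends to $1$, uniformly over FK measures. The large clusters of two neighboring occupied sites intersect, for otherwise the second condition would fail. By (F3), we can fix $L$ so that the occupied sites dominate a Bernoulli percolation of density $1-\epsilon$, with $\epsilon$ as small as we wish.

Now let $Q$ be a box with sides in $[\ell,\ell^3]$, where $\ell$ is large. The sites $y$ with $\gL_{3L}(Ly)\subset Q$ form a box $Q'$ with sides in $[\ell/2L,\ell^3]$. Consider two sites in a two-dimensional coordinate section of $Q'$. If they are not connected there in the Bernoulli percolation, some $*$-connected set of vacant sites meets every path between them. Let $s$ be its size. Either $s\ge\ell/2L$, or the set lies within distance $s$ of one of the two sites. The probability of this is at most
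\[
\sum_{s\ge1}Cs^2(C\epsilon)^s+\ell^6\sum_{s\ge\ell/2L}(C\epsilon)^s\le\frac12
\]
for $\epsilon$ small and $\ell$ large. By Harris' inequality and the domination, any two sites of $Q'$ are joined by an occupied path in $Q'$ with probability at least $2^{-d}$.

Each site of $Q$ is within distance $4L$ of some $Ly$ with $y\in Q'$. Hence, for $a,b\in Q$, an open path in $Q$ joins $\gL_{6L}(a)$ to $\gL_{6L}(b)$ with $\Pf_{Q^R}$-probability at least $2^{-d}$. If in addition all the bonds of $\Ef{Q^R}$ within distance $6L+R$ of $a$ or $b$ are open, then $a\lra b$. The FKG inequality and finite energy complete the proof. \qed

\end{document}
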